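# The maximum of the characteristic polynomial of the two-dimensional Coulomb gas at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the polynomial whose zeros are the $N$ particles of a two-dimensional Coulomb gas, for an arbitrary inverse temperature $\beta$ and a regular confining potential. We prove that the maximum of its centered log-modulus over a bulk set equals $\beta^{-1/2}(\log N-\frac34\log\log N)$ up to a tight error. We also show that, in the whole $L^1$-phase, every limit point of its normalized powers is mutually absolutely continuous with a Gaussian multiplicative chaos measure.

## 1. Introduction

Let $\beta>0$, and let $z_1,\dots,z_N\in\mathbb C$ have joint density proportional to

$$\prod_{i<j}|z_i-z_j|^\beta\prod_j e^{-\beta NV(z_j)}.$$

Write $\mu_V$ for the equilibrium measure and $\Sigma$ for its support. We assume that $V$ is *regular* in the following sense. It is smooth, $V(z)/\log|z|\to\infty$ at infinity, $\Sigma$ is connected with smooth boundary, and $\Delta V>0$ on $\Sigma$. Moreover, the function $V-\int\log|\cdot-w|\,d\mu_V(w)$, which is constant on $\Sigma$, is strictly larger outside $\Sigma$. The basic example is $V(z)=|z|^2/2$, which for $\beta=2$ gives the eigenvalues of a complex Ginibre matrix. Put

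$$p_N(z)=\prod_{j}(z-z_j),\qquad X_N(z)=\sqrt\beta\Big(\log|p_N(z)|-N\int\log|z-w|\,d\mu_V(w)\Big).$$

The main result of the article is the following.

**Theorem 1.1.** *Let $\beta>0$, let $V$ be regular, and let $\mathcal K\subset\operatorname{int}\Sigma$ be a compact set with non-empty interior. Then the sequence*

$$\max_{z\in\mathcal K}X_N(z)-\Big(\log N-\frac34\log\log N\Big)$$

*is tight.*

It is known that $X_N$ converges in law to a log-correlated Gaussian field $X$ on $\operatorname{int}\Sigma$ (Theorem 2.5). Fix a smooth radial probability density $\rho$ supported in $\{e^{-1}<|z|<1\}$, and set $\rho_s=s^{-2}\rho(\cdot/s)$. For $0<\gamma<2$, let

$$\mathcal M_\gamma=\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\gamma X*\rho_\epsilon(z)}dz$$

be the multiplicative chaos measure of $X$. Measures on $\operatorname{int}\Sigma$ carry the vague topology.

**Theorem 1.2.** *Let $\beta>0$, let $V$ be regular, and let $0<\gamma<2$.*

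*(a) If $\epsilon_N\to0$ and $\epsilon_N\sqrt N\to\infty$, then $(X_N,\ \epsilon_N^{\gamma^2/2}e^{\gamma X_N*\rho_{\epsilon_N}}dz)$ converges in law to $(X,\mathcal M_\gamma)$.*

*(b) The measures $N^{-\gamma^2/4}e^{\gamma X_N}dz$ are tight. In every subsequential limit taken jointly with $X_N$, the limiting measure and $\mathcal M_\gamma$ are almost surely mutually absolutely continuous.*

### 1.1. Background and motivation

Fyodorov, Hiary and Keating [15] predicted that characteristic polynomials of random matrices have the extreme values of log-correlated Gaussian fields. The signature of this universality class is a $\log\log N$ correction followed by fluctuations of order one.

On the circle this picture is now established. Webb [28] and Nikula, Saksman and Webb [20] proved that subcritical powers of the CUE characteristic polynomial converge to multiplicative chaos. The leading order of the maximum was found in [3]. For circular $\beta$-ensembles, tightness was proved in [12], convergence in law in [22], and the limit was recently identified in [18]. These works use either Toeplitz determinants or the independence of Verblunsky coefficients.

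In the plane, the Gaussian limit of $X_N$ is due to [24, 2] for $\beta=2$ and to [19, 7] for all $\beta$. For random matrices, the leading order of the maximum is known from [16, 13], and convergence to chaos from [9, 13, 11].

At general temperature there is no matrix model, and the microscopic state of the gas is not understood. To our knowledge, the best previous result is the law of large numbers $\max X_N/\log N\to1$. It was proved by Lambert, Leblé and Zeitouni [17] for the quadratic potential and by Peilen [23] for general potentials. Theorem 1.1 reduces their error from $o(\log N)$ to $O(1)$, which is optimal. Chaos measures of the mesoscopically smoothed field already play a role in [17]. Theorem 1.2(a) allows any diverging multiple of the interparticle distance, and part (b) concerns the polynomial itself.

We do not prove that the recentered maximum converges in law, nor that the density in Theorem 1.2(b) is constant. We expect both to require information about the microscopic state, which our argument never uses.

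### 1.2. Outline of the article

Section 2 states the main technical estimate, Proposition 2.3. It says that exponential moments of linear statistics involving all scales at once are Gaussian, with errors that are summable down to the microscopic scale.

Section 3 deduces Theorem 1.1. We use the barrier method going back to Bramson [10], in the spirit of [12, 4], together with a Fourier argument that converts real exponential moments into barrier probabilities. Section 4 proves Theorem 1.2, using the truncation of Berestycki [8] and an identification argument close to that of Shamov [26].

Sections 5–7 prove Proposition 2.3 from the loop equation. Its main error term is the anisotropy, or stress, of the gas. That this term is small was discovered in [19, 7] and extended to small scales in [25], by means of free energy expansions. We give a direct proof, valid under every measure of small relative entropy, by shearing the particles inside an ellipse. The use of a randomized displacement is related to the isotropic averaging of Thoma [27]. We then switch on the scales from the smallest to the largest, so that the entropy at scale $R$ is a power of $\log R$, whatever $N$ is.

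## 2. Definitions and required estimates

We dilate the plane by $\sqrt N$ and keep the name $z_j$ for the dilated particles. The background measure $\mu$ then has mass $N$ and density $\mu(z)=\Delta V(z/\sqrt N)/2\pi$ on $\sqrt N\Sigma$. Let $g=-\log|\cdot|$ and $\nu=\sum_j\delta_{z_j}-\mu$. The law $\mathbb P$ of the gas has density proportional to $e^{-\beta H}$, where

$$H=\frac12\iint_{x\ne y}g(x-y)\,d\nu\,d\nu+\sum_j\zeta(z_j)$$

and $\zeta$ vanishes on $\sqrt N\Sigma$. We work with the field

$$\Phi(x)=X_N(x/\sqrt N)-\sqrt\beta\Big(\frac1\beta-\frac14\Big)\log\mu(x).$$

The subtracted term is a fixed smooth function of $x/\sqrt N$ in the bulk, so it affects neither theorem.

All discs below have centers in the dilate of a fixed compact subset of $\operatorname{int}\Sigma$, and radii at most a small multiple of $\sqrt N$. Thus the bounded enlargements of them that we use remain in the bulk. Constants, including those implied by $\lesssim$, may depend on $\beta$, $V$, $\rho$ and this compact set. They never depend on $N$, positions or scales.

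Let $g_s=g*\rho_s$. By Newton's theorem, $g_s\le g$, with equality outside $D(0,s)$. Also $\nabla g_s=(1-\omega_s)\nabla g$, where the smooth cutoff $\omega_s(z)$ is the $\rho_s$-mass outside $D(0,|z|)$. Put $\Phi_t=\Phi*\rho_{e^t}$. Since $\log|p_N|$ is subharmonic and $\mu$ is bounded,

$$\Phi\le\Phi_t+Ce^{2t}\qquad(t\ge0).\tag{2.1}$$

For $u,u'\in C_c^\infty$ define

$$Y(u)=\frac1{2\pi}\int\Phi\,(-\Delta u),\qquad\langle u,u'\rangle=\frac1{2\pi}\int\nabla u\cdot\nabla u',\qquad\|u\|^2=\langle u,u\rangle.$$

Up to a deterministic constant, $Y(u)=-\sqrt\beta\,\nu(u)$. With $u^x_{s,t}=(g_{e^s}-g_{e^t})(\cdot-x)$ we have $Y(u^x_{s,t})=\Phi_s(x)-\Phi_t(x)$. Newton's theorem gives

$$\langle u^x_{s,t},u^y_{s',t'}\rangle=\big(\min(t,t')-\max(s,s',\log|x-y|)\big)_++O(1).\tag{2.2}$$

For $x=y$, polar coordinates show that these inner products are exactly the covariances of the increments $\bar B_t-\bar B_s$. Here $B$ is a Brownian motion, and $\bar B_t$ is the average of $B_{t+\log|z|}$ against $\rho(z)dz$.

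**Definition 2.1.** Let $s\ge1$. A function is *$s$-regular of size $a$* if its derivatives of order $k$ are bounded by $C_kas^{-k}$ for every $k\ge0$. It is an *$s$-bump* if it is also supported in a disc of radius $Cs$, or in a product of two such discs for a function of two points. The size is $1$ unless stated otherwise.

**Definition 2.2.** An *admissible potential* is a finite sum $u=\sum_{t\ge0}\varphi_t$, where each $\varphi_t$ is a sum of a bounded number of real $e^t$-bumps. We write $u^{<t}=\sum_{k<t}\varphi_k$ and

$$\mathcal R(u)=\log\mathbb Ee^{Y(u)}-\tfrac12\|u\|^2.$$

Cutting at integer levels shows that $u^x_{s,t}$ is admissible. Our main technical result is the following.

**Proposition 2.3.** *For admissible $u$ and every integer $t\ge0$,*

$$|\mathcal R(u^{<t+1})-\mathcal R(u^{<t})|\le Ce^{-t/13},$$

*where $C$ depends on $u$ only through the constants in Definitions 2.1 and 2.2. In particular $\mathcal R(u)=O(1)$, and $\mathcal R(u)=O(e^{-\tau/13})$ if $u^{<\tau}=0$.*

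We use two results about the gas from the literature. Let $\tilde\nu$ be obtained from $\nu$ by spreading the mass at each $z_i$ uniformly over the circle around it of radius $\frac14\min(1,\min_{j\ne i}|z_i-z_j|)$. Set

$$\mathcal E(x,s)=s^2+\int_{D(x,s)}|\nabla g*\tilde\nu|^2 .$$

**Theorem 2.4** (Armstrong and Serfaty [5]). *There are $c,C>0$ such that $\log\mathbb Ee^{c\mathcal E(x,s)}\le Cs^2$ for all bulk discs $D(x,s)$ with $s\ge1$.*

This is [5, Theorem 1], combined with the bound in that paper on the truncated field in terms of the local energy and the number of points. There the background is the thermal equilibrium measure, whose field differs from that of $\mu$ by a bounded amount in the bulk [6]. Scales below the minimal scale of [5] are covered by monotonicity.

**Theorem 2.5** (Leblé and Serfaty [19]). *The fields $X_N$ converge in law, as distributions on $\operatorname{int}\Sigma$, to a Gaussian field $X$ whose covariance is $-\log|z-w|$ plus a smooth function.*

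For a single test function $f$, this is [19, Theorem 1] applied to $g*f$, cut off outside a large disc. With probability tending to one, that disc contains all particles [1]. Convergence as random distributions follows from Lévy's theorem for such spaces [14]. In particular, $X_N*\rho_\delta$ is tight in the uniform norm on compact sets, locally uniformly in $\delta>0$.

## 3. Proof of Theorem 1.1 assuming the exponential estimates

Fix a small $\delta>0$ and put

$$n=\lfloor\log(\delta\sqrt N)\rfloor,\qquad m_n=2n-\tfrac34\log n,\qquad\lambda=m_n/n\in[1,2].$$

Then $m_n=\log N-\frac34\log\log N+O_\delta(1)$, and

$$e^{-\lambda^2s/2}\asymp e^{-2s}n^{3s/2n}\qquad(0\le s\le2n).\tag{3.1}$$

We also use the elementary bound $n^{3s/2n}\lesssim(1+s)^{3/2}$ for $0\le s\le n$. Define

$$S_t(x)=\Phi_t(x)-\Phi_n(x),\qquad W_t(x)=\lambda(n-t)-S_t(x).$$

For admissible $u_*$, let $\mathbb P_*$ be the probability measure proportional to $e^{Y(u_*)}\mathbb P$.

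### 3.1. Comparison with Gaussian walks

Let $\alpha=2/5$ and $d(t)=1+\min(t,n-t)$. Let $\mathcal G$ be the grid consisting of the integers $i^4\le n/2$ and $n-i^4\ge n/2$, for $i\ge0$. Its gaps near $t$ are $O(d(t)^{3/4})$, it has $O((1+t)^{1/4})$ points below $t$, and $\sum_{t\in\mathcal G}d(t)^{-3/8}=O(1)$.

We need some auxiliary noise. Fix an even Schwartz probability density whose Fourier transform is supported in $[-1,1]$. Let $b_t=\epsilon_1d(t)^{-3/8}$, with $\epsilon_1$ a small absolute constant. Let the variables $\xi_t(x)$ be independent of each other and of the gas, with $b_t\xi_t(x)$ having this density. Since $\alpha>3/8$, every moment of

$$\Xi(x)=\max_{t\in\mathcal G}\big(|\xi_t(x)|-d(t)^\alpha\big)_+$$

is bounded uniformly in $n$.

**Lemma 3.1.** *Let $\tau\in\mathcal G$, let $\sigma\in(\tau,n]$ be an integer, let $Z$ consist of one or two points, and let $u_*$ be admissible. Consider the vector $S=(Y(u^x_{t,\sigma}))$, indexed by $t\in\mathcal G\cap[\tau,\sigma)$ and $x\in Z$. Let $G$ be the Gaussian vector with means $\langle u_*,u^x_{t,\sigma}\rangle$ and covariances $\langle u^x_{t,\sigma},u^{x'}_{t',\sigma}\rangle$. Then there is a signed measure $\kappa$ such that*

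$$\operatorname{Law}_{\mathbb P_*}(S+\xi)=(\delta_0+\kappa)*\operatorname{Law}(G+\xi),\qquad\int(1+|v|_\infty)^p\,|\kappa|(dv)\le C_pe^{-\tau/15}\quad\text{for all }p .$$

*Proof.* Put $u_\eta=\sum\eta_{t,x}u^x_{t,\sigma}$. For $t\in\mathcal G\cap[\tau,\sigma)$ or $t=\infty$, let

$$q_t(\eta)=\exp\Big(\mathcal R\big((u_*+u_\eta)^{<t}\big)-\mathcal R(u_*^{<t})\Big).$$

This is a Laplace transform divided by a Gaussian one, so it extends to an entire function of $\eta$. We have $q_\tau=1$ and $\mathbb E_*e^{\eta\cdot S}=q_\infty(\eta)\,\mathbb Ee^{\eta\cdot G}$.

Let $t'$ be the level following $t$, and let $D_t=q_{t'}-q_t$. This function depends only on the $J\lesssim(1+t)^{1/4}$ coordinates whose level is at most $t$. For real $\eta$ with $|\eta|_1\le1$, Proposition 2.3 gives $|D_t(\eta)|\lesssim e^{-t/13}$. For complex $\eta$ with $|\eta|_1\le1$, we have

$$|q_{t'}(\eta)|\le q_{t'}(\operatorname{Re}\eta)\exp\big(\tfrac12\|u_{\operatorname{Im}\eta}^{<t'}\|^2\big)\lesssim e^{t},$$

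because $\min(t',\sigma)\le2t+C$. The same bound holds for $q_t$.

Now let $|\eta|_1\le\epsilon_2$. Apply the two-constants theorem to $z\mapsto D_t(\operatorname{Re}\eta+z\operatorname{Im}\eta/2\epsilon_2)$ in the upper half of the unit disc, at the point $z=2i\epsilon_2$. The semicircle has harmonic measure $O(\epsilon_2)$ from this point. Hence, for a small absolute $\epsilon_2$,

$$|D_t(\eta)|\lesssim e^{-t/14}\qquad(\eta\text{ complex},\ |\eta|_1\le\epsilon_2).$$

Choose $\epsilon_1$ so that $6\sum_tb_t\le\epsilon_2$. Let $\theta$ be an even smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\kappa_t$ be the signed measure on the $J$ relevant coordinates whose characteristic function is $D_t(i\eta)\prod\theta(\eta_{s,x}/b_s)$. The other coordinates are set to zero.

By Cauchy's estimates, derivatives of this function of order at most $p+2$ in each variable are bounded by $e^{-t/14}(C(1+t))^{CJ}$. Fourier inversion then gives

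$$\int(1+|v|_\infty)^p\,d|\kappa_t|\lesssim e^{-t/15}.$$

Take $\kappa=\sum_t\kappa_t$. The cutoffs equal $1$ wherever the characteristic function of $\xi$ is non-zero, so the two laws have the same characteristic function. ∎

For vectors indexed by $\mathcal G\cap[\tau,\sigma)$, and $y\ge1$, define

$$\mathfrak B_y=\{z:\ z_t\ge-y\,d(t)^\alpha\ \forall t,\ \ z_\tau\le y\,d(\tau)^\alpha\},$$

$$\mathfrak E=\{z:\ z_t\ge3d(t)^\alpha-\tau\ \forall t,\ \ |z_\tau|\le\tau\}.$$

The following Gaussian estimates are proved in Appendix A.

**Lemma 3.2.** *Let $\Gamma_t=\bar B_\sigma-\bar B_t$.*

*(i) $\mathbb P(\Gamma\in\mathfrak B_y)\le C(y+\tau+n-\sigma)^Cn^{-3/2}$.*

*(ii) Let $\sigma=n$, and let $a$ be a deterministic vector with entries $O(1)$. If $\tau$ is large and $n\ge n_0(\tau)$, then $\mathbb P(\Gamma+a+\xi\in\mathfrak E)\ge cn^{-3/2}$, with $c>0$ independent of $\tau$.*

**Corollary 3.3.** *In the setting of Lemma 3.1, suppose that the discs $D(x,e^\sigma)$, $x\in Z$, are disjoint. Suppose also that $|\lambda(\sigma-t)-\langle u_*,u^x_{t,\sigma}\rangle|\lesssim y$ for all $t$ and $x$. Then*

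$$\mathbb P_*\big((W_t(x)-W_\sigma(x))_t\in\mathfrak B_y\ \ \forall x\in Z\big)\le C(y+\tau+n-\sigma)^Cn^{-3|Z|/2}.$$

*Proof.* With probability at least $1/2$, adding the noise changes $\mathfrak B_y$ at most to $\mathfrak B_{y+C}$. So it suffices to bound the probability of the noisy event, to which Lemma 3.1 applies. For a given shift $v$ and given noise, each centered Gaussian walk must lie in $\mathfrak B_{C(y+\Xi+|v|_\infty)}$. The walks are independent. Apply Lemma 3.2(i) and integrate over $v$ and the noise. ∎

### 3.2. The upper bound

**Lemma 3.4.** *Let $Q$ be a bulk square of side $e^n$, and let $y\ge1$. Outside an event of probability at most $Cy^Ce^{-y}$, we have $W_t(x)\ge-y-d(t)^\alpha$ for all $x\in Q$ and $t\in\mathcal G$.*

*Proof.* Suppose the inequality fails, and let $\tau<n$ be the largest grid level at which it fails somewhere in $Q$. Divide $Q$ into $O(e^{2(n-\tau)})$ squares of side comparable to $e^\tau$. For a small square with center $x$, put

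$$O_x=\sup_{\text{square}}|S_\tau-S_\tau(x)|,\qquad w=W_\tau(x)+y+d(\tau)^\alpha .$$

For one of these squares, $O_x>w$ and the barrier holds at $x$ at all grid levels above $\tau$. Since $1\le\lambda\le2$,

$$\mathbf 1\{O_x>w\}\le\exp(3O_x-\lambda w-|w|).$$

By Sobolev's inequality, $O_x$ is at most a constant times the sum, over multi-indices $1\le|k|\le3$, of the average of $e^{|k|\tau}|\partial^kS_\tau|$ over the square. By Jensen's inequality, $e^{3O_x}$ is therefore at most a constant times an average of terms $e^{Y(u')}$, where

$$u'=\pm Ce^{|k|\tau}\partial^ku^z_{\tau,n}$$

and $z$ lies in the square. The level $j$ part of $u'$ is an $e^j$-bump of size $e^{\tau-j}$. Hence $u'$ is admissible, $\|u'\|=O(1)$, and $\langle u',u^x_{t,n}\rangle=O(1)$ for all $t$.

Take $u_*=\lambda u^x_{\tau,n}+u'$. By Proposition 2.3 and (2.2), the probability associated with one square is at most

$$Ce^{-\lambda^2(n-\tau)/2-\lambda y-\lambda d(\tau)^\alpha}\ \sup_{u'}\ \mathbb E_*\big[e^{-|w|};\ \text{barrier above }\tau\big].$$

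The last expectation is at most $1$. Splitting according to the integer part of $|w|$ and using Corollary 3.3, it is also at most $C(y+\tau)^Cn^{-3/2}$. Use the first bound for $\tau\ge n/2$ and the second for $\tau<n/2$. By (3.1), the total probability is at most

$$C\sum_\tau(y+d(\tau))^Ce^{-y-d(\tau)^\alpha}\lesssim y^Ce^{-y}.\qquad∎$$

Take $t=0$ in the lemma, cover $\sqrt N\mathcal K$ by boundedly many squares, and use (2.1). This shows that $\max(\Phi-\Phi_n)-m_n$ is bounded above in probability. Since $\Phi_n$ is tight in the uniform norm, the upper bound in Theorem 1.1 follows.

### 3.3. The lower bound

Fix a closed disc in the interior of $\mathcal K$, and let $\mathcal L$ be the set of points of $\mathbb Z^2$ in its dilate. Then $|\mathcal L|\asymp\delta^{-2}e^{2n}$. We will choose a large fourth power $\tau$, then a large constant $K$, and finally a small $\delta$. For $x\in\mathcal L$ let

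$$Z_x=\exp\big(\lambda S_\tau(x)-\tfrac12\lambda^2\|u^x_{\tau,n}\|^2\big),\qquad E_x=\{W(x)+\xi(x)\in\mathfrak E\}.$$

For an integer $t$, let $t^+$ be the least grid point that is at least $t$. Define $E_x'\subset E_x$ by requiring in addition that

$$\Xi(x)\le K,\qquad|W_t(x)-W_{t^+}(x)|\le K+d(t)^\alpha\quad\text{for all integers }t\in[\tau,n].$$

We apply the second moment method to $\mathcal N=\sum_{x\in\mathcal L}Z_x\mathbf 1_{E'_x}$.

Let $p$ be the probability in Lemma 3.2(ii), with $a_t=\lambda(n-t)-\lambda\langle u^x_{\tau,n},u^x_{t,n}\rangle$. It does not depend on $x$, and $p\ge cn^{-3/2}$. Proposition 2.3 and Lemmas 3.1 and 3.2 give

$$\mathbb E[Z_x;E_x]=(1+o_\tau(1))\,p,\qquad\mathbb E[Z_xZ_y;E_x\cap E_y]=(1+o_\tau(1))\,p^2\quad\text{if }|x-y|\ge5e^n.\tag{3.2}$$

Indeed, in the second case the two Gaussian walks are independent. In both cases the measure $\kappa$ contributes a relative error $O(\tau^Ce^{-\tau/15})$.

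**Lemma 3.5.** *For fixed $\tau$, we have $\mathbb E[Z_x;E_x\setminus E_x']\le o_K(1)\,n^{-3/2}$.*

*Proof.* Given the noise, $E_x$ implies $W(x)\in\mathfrak B_{\tau+1+\Xi(x)}$. By Corollary 3.3, the event $\Xi(x)>K$ thus contributes at most

$$Cn^{-3/2}\,\mathbb E[(\tau+\Xi)^C;\Xi>K].$$

Now suppose that $\Xi(x)\le K$ and that the oscillation bound fails at $t$. Write $d=d(t)$ and $\theta=cd^{\alpha-3/4}$ with $c$ small. Bound the indicator of failure by

$$\sum_\pm e^{\pm\theta(W_t-W_{t^+})-\theta(K+d^\alpha)}.$$

The additional tilt is admissible. It multiplies the total mass by at most $Ce^{C\theta^2d^{3/4}}$, and it shifts the Gaussian means by $O(d^\alpha)$. By Corollary 3.3, the contribution of $t$ is at most

$$C(K+d)^C\exp\big(-cKd^{-7/20}-c'd^{1/20}\big)\,n^{-3/2}.$$

The sum over $t$ is $o_K(1)n^{-3/2}$. ∎

In the next lemma constants may depend on $\tau$ and $K$, but not on $\delta$.

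**Lemma 3.6.** *We have $\sum_{y:\,|x-y|<5e^n}\mathbb E[Z_xZ_y;E_x'\cap E_y']\lesssim e^{2n}n^{-3}$.*

*Proof.* On $E_x'$ the following event holds:

$$H_x=\big\{|W_\tau(x)|\le C,\ \ W_t(x)\ge\tfrac12d(t)^\alpha-C\text{ for all integers }t\in[\tau,n]\big\}.$$

On $H_x$ we have $Z_x\lesssim e^{\lambda^2n/2}\asymp e^{2n}n^{-3/2}$. It therefore suffices to show that $\sum_y\mathbb P(H_x\cap H_y)\lesssim e^{-2n}$.

Let $\sigma\ge\tau$ be the largest integer with $5e^\sigma\le|x-y|$, or $\sigma=\tau$ if there is none. Write $d=d(\sigma)$. There are $O(e^{2\sigma})$ points $y$ for each $\sigma$, so it is enough to prove

$$\mathbb P(H_x\cap H_y)\lesssim e^{-2n-2\sigma}d^Ce^{-d^\alpha/2}.\tag{3.3}$$

Note that on $H_y$,

$$Y(u^y_{\tau,\sigma})=\lambda\sigma+W_\sigma(y)+O(1).$$

*Suppose that $\sigma\le n/2$.* Take $u_*=\lambda u^x_{\tau,n}+\lambda u^y_{\tau,\sigma}$. By (2.2), $\|u_*\|^2=\lambda^2(n+\sigma)+O(1)$, and the Gaussian means of $W(x)$ are $O(1)$. On $H_x\cap H_y$ we have $Y(u_*)\ge\lambda^2(n+\sigma)+\frac12d^\alpha-C$. Hence

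$$\mathbb P(H_x\cap H_y)\lesssim e^{-\lambda^2(n+\sigma)/2}e^{-d^\alpha/2}\,\mathbb P_*(H_x).$$

Corollary 3.3 gives $\mathbb P_*(H_x)\lesssim n^{-3/2}$, and (3.3) follows from (3.1).

*Suppose that $\sigma>n/2$.* Take

$$u_*=\lambda(u^x_{\tau,\sigma}+u^y_{\tau,\sigma})+\tfrac\lambda2(u^x_{\sigma,n}+u^y_{\sigma,n}).$$

Again $\|u_*\|^2=\lambda^2(n+\sigma)+O(1)$, and the Gaussian means of both walks $W_t-W_\sigma$ are $O(1)$. Split according to the integer parts $k,k'\ge\frac12d^\alpha-C$ of $W_\sigma(x)$ and $W_\sigma(y)$. On the corresponding event,

$$Y(u_*)\ge\lambda^2(n+\sigma)+\tfrac\lambda2(k+k')-C,$$

and both walks $W_t-W_\sigma$ lie in $\mathfrak B_{C+|k|+|k'|}$. Corollary 3.3 with two centers gives

$$\mathbb P(H_x\cap H_y)\lesssim e^{-\lambda^2(n+\sigma)/2}\,n^{-3}\sum_{k,k'}(d+|k|+|k'|)^Ce^{-\lambda(k+k')/2}.$$

By (3.1), this again implies (3.3). ∎

*Proof of Theorem 1.1.* Only the lower bound remains. By (3.2), Lemmas 3.5 and 3.6, and the Cauchy–Schwarz inequality,

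$$\liminf_{N\to\infty}\mathbb P(\mathcal N>0)\ge\frac{(1-o_\tau(1)-o_K(1))^2}{1+o_\tau(1)+C_{\tau,K}\,\delta^2}.$$

Choosing $\tau$, $K$ and $\delta$ in this order makes the right-hand side as close to $1$ as we wish. If $\mathcal N>0$, then some $x\in\mathcal L$ satisfies $\Phi_\tau(x)\ge m_n+\Phi_n(x)-C_{\tau,K}$. Now $\Phi_\tau(x)$ is an average of values of $\Phi$ in $\sqrt N\mathcal K$, and $\Phi_n$ is tight in the uniform norm. This proves the lower bound. ∎

## 4. Proof of Theorem 1.2 assuming the exponential estimates

It suffices to work in a bulk disc $D$ of small radius $\delta$. In this section positions are macroscopic, $n=\log(\delta\sqrt N)$ need not be an integer, and $X_N$ denotes the recentered field $\Phi(\sqrt N\,\cdot)$.

Put $\Psi_N=X_N-X_N*\rho_\delta$. For a test function $f$ supported near $D$ we have $\Psi_N(f)=Y(u_f)$, where $u_f$ is an $e^n$-bump. By Proposition 2.3, the limit $\Psi=X-X*\rho_\delta$ is, near $D$, a centered Gaussian field with covariance

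$$\mathsf C(x,y)=(g-2g_\delta+g_\delta*\rho_\delta)(x-y).$$

Let $\mathsf M$ be its chaos measure on $D$ with parameter $\gamma$, normalized so that its mean is Lebesgue measure. For $\tau=\tau_N\ge0$ with $e^\tau=o(\sqrt N)$, set

$$\mathsf m_N^\tau(dx)=\exp\big(\gamma Y(u^x_{\tau,n})-\tfrac12\gamma^2\|u^x_{\tau,n}\|^2\big)\,dx .$$

**Lemma 4.1.** *Let $\varepsilon=\limsup e^{-\tau_N/13}$. The measures $\mathsf m^\tau_N$ are tight. Every joint limit $(X,\mathsf m)$ satisfies, for all squares $A\subset D$,*

$$\mathbb E\big[(\mathsf m(A)-\mathsf M(A))^2\mid\Psi\big]\le C\varepsilon\,\mathsf M(A)^2.$$

*Proof.* We first show that the total masses are uniformly integrable and that $\mathsf m$ has no atoms. Take $\gamma'>\gamma$ close to $\gamma$, and let $\gamma''=2\gamma-\gamma'>0$. Call $x$ good if

$$Y(u^x_{n-j,n})\le\gamma'j\quad\text{for all integers }j\in[j_0,n-\tau].$$

By the exponential Chebyshev inequality and Proposition 2.3, the expected mass of the bad points is at most $C\sum_{j\ge j_0}e^{-(\gamma'-\gamma)^2j/2}$.

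For two points $x,y$, let $j$ be the integer part of $\min(\log^+(\delta/|x-y|),\,n-\tau)$. If $j\ge j_0$, bound the indicator that $x$ is good by $\exp(\gamma''(\gamma'j-Y(u^x_{n-j,n})))$. Proposition 2.3 and (2.2) then show that the two-point density of the good part is at most

$$C_{j_0}|x-y|^{-(\gamma^2-\gamma''^2/2)}.$$

For $j<j_0$ this bound holds without using the indicator. The exponent is less than $2$ when $\gamma'$ is close to $\gamma$. Thus the good part is bounded in $L^2$ and its limits have no atoms. Letting $j_0\to\infty$ proves both claims.

Next, tilt by the density of $\mathsf m_N^\tau$ at one point $x$, or at two distinct points $x,y$. The total mass of the tilt equals its Gaussian value up to a factor $\exp(O(e^{-\tau/13}))$. Adding $u_f$ changes only the top levels of the potential, so it changes $\mathcal R$ by $o(1)$. Under these tilts, $\Psi_N$ therefore converges in finite-dimensional distributions to $\Psi+\gamma\mathsf C(x,\cdot)$, respectively $\Psi+\gamma\mathsf C(x,\cdot)+\gamma\mathsf C(y,\cdot)$.

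By the Cameron–Martin formula, these are the laws of $\Psi$ under the corresponding tilts by $\mathsf M$. Test against bounded non-negative continuous functions of finitely many $\Psi(f)$. Using uniform integrability for one point and Fatou's lemma for two, we obtain

$$e^{-C\varepsilon}\mathsf M\le\mathbb E[\mathsf m\mid\Psi]\le e^{C\varepsilon}\mathsf M,\qquad\mathbb E[\mathsf m\otimes\mathsf m\mid\Psi]\le e^{C\varepsilon}\,\mathsf M\otimes\mathsf M\quad\text{off the diagonal}.$$

Since $\mathsf m$ has no atoms, the diagonal carries no mass. Expanding the square finishes the proof. ∎

*Proof of Theorem 1.2.* For (a), take $e^{\tau_N}=\epsilon_N\sqrt N$. Then $\varepsilon=0$, so $\mathsf m=\mathsf M$. The measure in (a) equals $c_\delta e^{\gamma X_N*\rho_\delta}\mathsf m_N^\tau$ for a constant $c_\delta$. The same identity for the Gaussian field shows that $c_\delta e^{\gamma X*\rho_\delta}\mathsf M=\mathcal M_\gamma$. This proves (a).

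For (b), let $\tau$ be a fixed integer. By (2.1) and Jensen's inequality,

$$e^{\gamma\Phi}\le C_\tau e^{\gamma\Phi_\tau},\qquad e^{\gamma\Phi_\tau}\le e^{\gamma\Phi}*\rho_{e^\tau}.$$

Tightness follows. Pass to a further subsequence along which all the $\mathsf m_N^\tau$, $\tau\in\mathbb N$, converge jointly, with limits $\mathsf m^\tau$. The two inequalities show that the limit in (b) is equivalent on $D$ to every $\mathsf m^\tau$.

Now sum over the dyadic squares $A\subset D$ of a given generation. By Lemma 4.1, $\sum_A\mathsf m^0(A)^2/\mathsf M(A)$ has conditional expectation at most $C\mathsf M(D)$. These sums increase under refinement, so they are almost surely bounded. Hence $\mathsf m^0\ll\mathsf M$.

The lemma also gives $\sum_A\mathbb E|\mathsf m^\tau(A)-\mathsf M(A)|\lesssim e^{-\tau/26}$. Thus $\mathsf m^\tau\to\mathsf M$ in expected total variation as $\tau\to\infty$. Since the $\mathsf m^\tau$ are all equivalent, $\mathsf M\ll\mathsf m^0$. ∎

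## 5. The loop equation and a priori bounds

The rest of the article proves Proposition 2.3. We begin with some deterministic consequences of an energy bound.

**Lemma 5.1.** *Let $s\ge1$ and $\mathcal E=\mathcal E(x,Cs)$.*

*(i) The disc $D(x,s)$ contains $O(s^2+\mathcal E^{1/2})$ particles.*

*(ii) If $\varphi$ is supported in $D(x,s)$, then $|\nu(\varphi)|\lesssim s\|\nabla\varphi\|_\infty\mathcal E^{1/2}$.*

*(iii) For $k\ge1$, we have $|\nabla^kg_s*\nu|\lesssim s^{-k}\mathcal E^{1/2}$ on any bounded dilate of $D(x,s)$.*

*Proof.* We have $2\pi\tilde\nu(\varphi)=\int\nabla\varphi\cdot\nabla g*\tilde\nu$. Taking for $\varphi$ a cutoff equal to $1$ on $D(x,s+1)$ gives (i). Replacing $\tilde\nu$ by $\nu$ costs at most $\|\nabla\varphi\|_\infty$ per nearby particle, which gives (ii).

For (iii), Cauchy–Schwarz bounds $\nabla^{k-1}\rho_s*(\nabla g*\tilde\nu)$ as required. Replacing $\tilde\nu$ by $\nu$ costs $O(s^{-k-1})$ per particle within distance $s+1$. By Newton's theorem it costs nothing for the other particles. ∎

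For a compactly supported vector field $v$, define the anisotropy

$$\mathsf A(v)=\frac12\iint_{x\ne y}k_v\,d\nu\,d\nu,\qquad k_v(x,y)=\frac{(v(x)-v(y))\cdot(x-y)}{|x-y|^2}.$$

We recall the loop equation in the form we need.

**Lemma 5.2.** *Let $\varphi,f\in C_c^\infty$ be supported in the bulk, let $v=\nabla\varphi/\mu$, and let $\mathbb P_f\propto e^{\nu(f)}\mathbb P$. Then*

$$2\pi\beta\,\mathbb E_f\nu(\varphi)=\mathbb E_f\Big[\beta\mathsf A(v)+\sum_j(\operatorname{div}v+v\cdot\nabla f)(z_j)\Big].$$

*Proof.* Let $U=-g*\mu$. On the support of $v$, its gradient is that of the external potential. Integration by parts gives

$$\int k_v(x,y)\,d\mu(y)=v\cdot\nabla U(x)-2\pi\varphi(x),\qquad\frac12\iint k_v\,d\mu\,d\mu=\int v\cdot\nabla U\,d\mu .$$

Hence

$$\sum_jv(z_j)\cdot\nabla_jH=-\sum_{i<j}k_v(z_i,z_j)+\sum_jv\cdot\nabla U(z_j)=-\mathsf A(v)+2\pi\nu(\varphi).$$

Now integrate by parts against the density of $\mathbb P_f$. ∎

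From now on, sums over scales $s$ run over powers of two, and $L_R=1+\log R$. Let $v$ be supported in $D(x_0,R)$, with $R$ a power of two. Inserting $1=\omega_1+\sum_{s<R}(\omega_{2s}-\omega_s)+(1-\omega_R)$, evaluated at $x-y$, gives

$$\mathsf A(v)=\frac12\iint_{x\ne y}k_v\,\omega_1\,d\nu\,d\nu+\frac12\sum_{1\le s<R}\iint k_v(\omega_{2s}-\omega_s)\,d\nu\,d\nu-\nu\big(v\cdot\nabla g_R*\nu\big).\tag{5.1}$$

Localize the term of scale $s$ to squares of side $s$, and apply Lemma 5.1(ii) in each variable. Use part (i) for the first term, and parts (ii) and (iii) for the last. Summing the energies of the squares, we get

$$|\mathsf A(v)|\lesssim L_R\,\|\nabla v\|_\infty\,\mathcal E(x_0,CR).\tag{5.2}$$

We will repeatedly use the entropy inequality

$$\mathbb E_{\mathbb Q}F\le\operatorname{Ent}(\mathbb Q|\mathbb P)+\log\mathbb Ee^F.$$

The next lemma is a version, with a harmless logarithmic loss, of a bound in [25].

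**Lemma 5.3.** *If $\varphi$ is supported in a disc of radius $R$ and $\|\nabla^2\varphi\|_\infty\le R^{-2}$, then $\mathbb E\exp(c\,\nu(\varphi)^2/L_R^2)\le C$.*

*Proof.* Let $\Lambda(a)=\log\mathbb Ee^{a\nu(\varphi)}$, and let $h_a$ be the relative entropy of $\mathbb P_{a\varphi}$. By convexity,

$$h_a=a\Lambda'(a)-\Lambda(a)\le|a|\big(|\Lambda'(a)|+|\Lambda'(0)|\big).$$

Lemma 5.2, (5.2), Theorem 2.4 and the entropy inequality give

$$|\Lambda'(a)|\lesssim(L_R+|a|)(1+h_a/R^2).$$

For $|a|\le cR/L_R$ with $c$ small, the entropy term can be absorbed, and so $|\Lambda'(a)|\lesssim L_R+|a|$.

For larger $|a|$, Lemma 5.1(ii) gives $a\nu(\varphi)\le c\mathcal E+Ca^2$. Thus $\Lambda(a)\lesssim R^2+a^2\lesssim L_R^2a^2$. In all cases $\Lambda(a)\lesssim1+L_R^2a^2$, which implies the claim. ∎

**Corollary 5.4.** *Let $\operatorname{Ent}(\mathbb Q|\mathbb P)\le h$ with $h\ge1$. Put $\bar h=hL_R^2$, and let $1\le s\lesssim R$.*

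*(a) $\mathbb E_{\mathbb Q}\mathcal E(x,s)\lesssim hs^2$, and $\mathbb E_{\mathbb Q}|\nu|(A)^2\lesssim h$ for unit squares $A$.*

*(b) $\mathbb E_{\mathbb Q}\nu(\varphi)^2\lesssim\bar h$ for $s$-bumps $\varphi$, and $\mathbb E_{\mathbb Q}|\iint k\,d\nu\,d\nu|\lesssim\bar h$ for $s$-bumps $k(x,y)$.*

*(c) If $\psi$ is a random $s$-bump of size $\mathcal E(x,Cs)^{1/2}$, supported in a fixed disc, then $\mathbb E_{\mathbb Q}|\nu(\psi)|\lesssim\bar hs$.*

*Proof.* Part (a) and the first bound in (b) follow from the entropy inequality. For the other claims, expand $k$ or $\psi$ in a Fourier series on a box of side $Cs$, multiplied by fixed cutoffs. The coefficients decay faster than any power, while the norms of the modes grow polynomially. Apply Cauchy–Schwarz to each term. ∎

We apply (b) after localizing by a partition of unity. An $s$-regular kernel of size $a$, whose support is covered by $m$ products of squares of side $s$, then contributes $O(\bar ham)$. At unit scale, (a) gives the same conclusion for kernels that are merely bounded. We refer to this as *box counting*.

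## 6. Isotropy of the stress

The bound (5.2) does not make $\mathsf A(v)$ small when $v$ is the gradient of a bump. The required gain is the following.

**Proposition 6.1.** *Let $v$ be a vector field that is an $R$-bump of size $1/R$. Let $\operatorname{Ent}(\mathbb Q|\mathbb P)\le h$ with $h\ge1$. Then*

$$\Big|\mathbb E_{\mathbb Q}\Big[\mathsf A(v)+\frac14\sum_j\operatorname{div}v(z_j)\Big]\Big|\lesssim hL_R^2R^{-1/12}.$$

For bounded $R$ this follows from (5.2), so assume that $R$ is large. Choose powers of two $\ell\asymp R^{1/4}$ and $w\asymp\ell^{1/3}$, and put $\epsilon_0=\ell^{-1/3}$. For a real $2\times2$ matrix $M$ and a function $a$, define

$$\mathsf T_M(a)=\frac12\iint_{x\ne y}a(x)\,\omega_w(z)\,\frac{Mz\cdot z}{|z|^2}\,d\nu(x)\,d\nu(y),\qquad z=x-y.$$

This depends only on the symmetric part of $M$. Let $M$ be one of

$$M_1=\begin{pmatrix}0&2\\-1&0\end{pmatrix},\qquad M_2=\begin{pmatrix}1&2\\-2&-1\end{pmatrix}.$$

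Their symmetric parts span the traceless symmetric matrices. Both have trace zero and positive determinant, so $e^{\epsilon M}$ preserves area and a Euclidean norm $|\cdot|_M$.

Let $\chi_0$ be smooth and decreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put

$$\chi(x)=\chi_0\big((|x-x_0|_M-\ell)/w\big).$$

We call the set $\{\ell\le|x-x_0|_M\le\ell+w\}$ the *layer*. It has area $O(\ell w)$.

**Lemma 6.2.** *Uniformly in $x_0$, we have $|\mathbb E_{\mathbb Q}\mathsf T_M(\chi^2)|\lesssim\bar h\,\ell^{5/3}$.*

*Proof.* We first record the cost of the cutoff. Let $\varphi$ be an $s$-bump with $w\le s\lesssim\ell$. A Whitney decomposition relative to the layer writes $\chi\varphi$ as a sum of $r$-bumps, $w\le r\le s$, with $O(s/r)$ bumps at scale $r$. Therefore

$$\big(\mathbb E_{\mathbb Q}\nu(\chi\varphi)^2\big)^{1/2}\lesssim(s/w)\,\bar h^{1/2},\tag{6.1}$$

and the same holds with $1-\chi$. In Corollary 5.4(b) and (c), each such cutoff thus costs a factor $s/w$. It costs nothing if $s\le w$, or if the support of the bump misses the layer.

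*Step 1: a random shear.* Let $\epsilon$ be uniform on $[\epsilon_0,2\epsilon_0]$, and put $Tx=x_0+e^{\epsilon M}(x-x_0)$. Let $\eta_1,\dots,\eta_N$ be independent and uniform on $[0,1]$. Set $z_i'=Tz_i$ if $\eta_i\le\chi(z_i)$, and $z_i'=z_i$ otherwise.

For fixed $\epsilon$ and $\eta_i$, the map $z_i\mapsto z_i'$ equals $T$ on a $T$-invariant ellipse and the identity outside it. It is therefore a bijection preserving Lebesgue measure, and

$$\mathbb Ee^{-\beta(H(z')-H(z))}=1.$$

Let $\Delta$ be the average of $H(z')-H(z)$ over $\epsilon$ and $\eta$. Jensen's inequality gives $\mathbb Ee^{-\beta\Delta}\le1$, and hence

$$\mathbb E_{\mathbb Q}\Delta\ge-h/\beta.\tag{6.2}$$

We will bound $\Delta$ from above. For a measure $m$, write $Pm=m+T_*(\chi m)-\chi m$, and let $b=P\mu-\mu$. Expanding the energy shows that $\Delta$ is the average over $\epsilon$ of $\frac12\mathrm I+\mathrm{II}+\mathrm{III}$, where

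$$\begin{aligned}
\mathrm I&=\iint_{x\ne y}\chi(x)\chi(y)\big[g(e^{\epsilon M}(x-y))-g(x-y)\big]\,d\nu\,d\nu,\\
\mathrm{II}&=\iint_{x\ne y}\chi(x)(1-\chi(y))\big[g(Tx-y)-g(x-y)\big]\,d\nu\,d\nu,\\
\mathrm{III}&=(P\nu)(g*b)+\tfrac12\int b\,(g*b).
\end{aligned}$$

*Step 2: the background.* The function $b=\chi\cdot(\mu\circ T^{-1}-\mu)$ has integral zero and is supported in $D(x_0,C\ell)$. Since $R\lesssim\sqrt N$, it is $O(\ell/R)$. Thus both $(g-g_\ell)*b$ and $g_\ell*b$ are $O(\ell^3/R)$. Write

$$(P\nu)(g*b)=(P\nu)\big((g-g_\ell)*b\big)+(P\nu-\nu)(g_\ell*b)+\int b\,(g_\ell*\nu).$$

The first two terms involve only the charges in $D(x_0,C\ell)$, and the third is bounded using Lemma 5.1(iii). We obtain $\mathbb E_{\mathbb Q}|\mathrm{III}|\lesssim h\ell^5/R\lesssim h\ell$.

In the next two steps we use the decomposition

$$g=(g-g_1)+\sum_{1\le s<\ell}(g_s-g_{2s})+g_\ell .$$

*Step 3: pairs that move together.* With $G_s=g_s-g_{2s}$, Taylor's formula gives

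$$G_s(e^{\epsilon M}z)-G_s(z)=-\epsilon\,(\omega_{2s}-\omega_s)(z)\frac{Mz\cdot z}{|z|^2}+\big(\text{an }s\text{-bump of size }\epsilon^2\big).$$

For $g-g_1$ the same holds with $\omega_1$ in the main term, and with a remainder that is $O(\epsilon^2)$ and supported in $D(0,2)$.

For the scales $s<w$, box counting bounds the remainders by $\bar h\epsilon^2\sum_s\ell^2/s^2\lesssim\bar h\epsilon^2\ell^2$. Replacing $\chi(x)\chi(y)$ by $\chi(x)^2$ in the main terms costs $O(\bar h\epsilon\ell w)$.

For $w\le s<\ell$, the whole difference is an $s$-bump of size $\epsilon$. There are $O(\ell^2/s^2)$ squares away from the layer and $O(\ell/s)$ near it. By (6.1), the contribution is at most

$$C\bar h\epsilon\big(\ell^2/s^2+(\ell/s)(s/w)^2\big).$$

The piece $g_\ell$ obeys the same bound with $s=\ell$. All these smooth kernels vanish on the diagonal. Summing over the scales,

$$\tfrac12\mathbb E_{\mathbb Q}\mathrm I=-\epsilon\,\mathbb E_{\mathbb Q}\mathsf T_M(\chi^2)+O\big(\bar h(\epsilon^2\ell^2+\ell w+\ell^2/w^2)\big).$$

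*Step 4: pairs that are separated.* Since $T$ preserves $|x-x_0|_M$, a piece of range $s$ in $\mathrm{II}$ involves only points within distance $Cs$ of the layer.

For the smooth pieces we may restore the diagonal. This costs $O(\log\ell)$ per particle in the layer, and hence $O(\bar h\ell w)$ in total. The scales $1\le s<w$ then contribute $O(\bar h\sum_s\ell w/s^2)=O(\bar h\ell w)$. By (6.1), the scales $w\le s<\ell$ contribute

$$O\Big(\bar h\sum_s(\ell/s)(s/w)^2\Big)=O(\bar h\ell^2/w^2).$$

For $g_\ell$, write $1-\chi(y)$ as a difference of two terms. The term containing $\chi(y)$ has an $\ell$-regular kernel of size $\epsilon$, and contributes $O(\bar h\epsilon\ell^2/w^2)$. The other term is $\nu(\chi\cdot(\psi\circ T-\psi))$ with $\psi=g_\ell*\nu$. By Lemma 5.1(iii), $\psi\circ T-\psi$ is $\ell$-regular of size $\epsilon\,\mathcal E(x_0,C\ell)^{1/2}$ near the ellipse. Corollary 5.4(c) and (6.1) bound this term by $O(\bar h\epsilon\ell^2/w)$.

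It remains to treat $G=g-g_1\ge0$, for which we need only an upper bound. Since $G$ is integrable, the terms containing a factor $\mu$ contribute $O(h\ell w)$. In the sum over pairs of particles, we drop the non-positive terms involving $-G(x-y)$.

As $\epsilon$ varies, $Tx$ traverses an arc of length comparable to $\epsilon_0\ell\ge1$. The average of $G(Tx-y)$ over $\epsilon$ is therefore $O(1/(\epsilon_0\ell))$, uniformly in $y$. For $x$ in a given unit square, it vanishes unless $y$ lies in one of $O(\epsilon_0\ell)$ unit squares. By Corollary 5.4(a), this sum also contributes $O(h\ell w)$.

*Step 5: conclusion.* Collecting the estimates,

$$\mathbb E_{\mathbb Q}\Delta\le-\tfrac32\epsilon_0\,\mathbb E_{\mathbb Q}\mathsf T_M(\chi^2)+C\bar h\big(\epsilon_0^2\ell^2+\ell w+\ell^2/w^2+\epsilon_0\ell^2/w\big).$$

Each of the four error terms is comparable to $\ell^{4/3}$. With (6.2), this gives $\mathbb E_{\mathbb Q}\mathsf T_M(\chi^2)\lesssim\bar h\ell^{5/3}$. Repeating the argument with $-M$ gives the opposite bound. ∎

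*Proof of Proposition 6.1.* We use (5.1). By Lemma 5.1(iii) and Corollary 5.4(c), its last term contributes $O(\bar h/R)$. By box counting, the scales $s\ge w$ contribute $O(\bar h/w^2)$.

At the smaller scales, replace $v(x)-v(y)$ by $Dv(x)(x-y)$. The error kernel at scale $s$ has size $sR^{-3}$, so the total error is $O(\bar h/R)$. Write the symmetric part of $Dv$ as that of $\frac12(\operatorname{div}v)I+a_1M_1+a_2M_2$, where $a_1,a_2$ are $R$-bumps of size $R^{-2}$. We are left with

$$\tfrac12\mathsf T_I(\operatorname{div}v)+\mathsf T_{M_1}(a_1)+\mathsf T_{M_2}(a_2).$$

The kernel of $\mathsf T_I$ is $w$-regular across the diagonal. Restoring the diagonal and box counting give

$$\tfrac12\mathbb E_{\mathbb Q}\mathsf T_I(\operatorname{div}v)=-\tfrac14\mathbb E_{\mathbb Q}\sum_j\operatorname{div}v(z_j)+O(\bar h/w^2).$$

Finally, let $\chi$ be the cutoff associated with $M_i$, centered at the origin, and set $\tilde a_i=a_i*\chi^2/\int\chi^2$. Then $\mathsf T_{M_i}(\tilde a_i)$ is a superposition of the quantities in Lemma 6.2, with total weight $O(\ell^{-2})$. Its expectation is therefore $O(\bar h\ell^{-1/3})$. The difference $a_i-\tilde a_i$ is an $R$-bump of size $\ell R^{-3}$, and by box counting it contributes $O(\bar h\ell/R)$. All errors are $O(\bar hR^{-1/12})$. ∎

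## 7. Integrating the loop equation

*Proof of Proposition 2.3.* Let $R=e^t$ and $\theta\in[0,1]$. Put $u_\theta=u^{<t}+\theta\varphi_t$ and $f=-\sqrt\beta\,u_\theta$. We first bound the relative entropy $h$ of $\mathbb P_f$. By Jensen's inequality,

$$h\le\mathbb E_f\nu(f)-\mathbb E\nu(f).$$

The function $f$ is a sum of $O(1+t)$ bumps, all of scale at most $R$. Corollary 5.4(b) therefore gives $h\lesssim(1+t)^2\sqrt{1+h}$. Hence $h\lesssim(1+t)^4$, uniformly in $N$.

Let $\varphi$ be one of the bumps in $\varphi_t$, and let $v=\nabla\varphi/\mu$. Then $\operatorname{div}v$ is an $R$-bump of size $R^{-2}$, and $v\cdot\nabla f$ is a sum of $O(1+t)$ bumps of size at most $1/R$. By Corollary 5.4(b), the sums over particles in Lemma 5.2 and Proposition 6.1 may be replaced by integrals against $\mu$, with error $O((1+t)^C/R)$. These integrals are

$$\int\operatorname{div}v\,d\mu=\int\Delta\varphi\,\log\mu,\qquad\int v\cdot\nabla f\,d\mu=\int\nabla\varphi\cdot\nabla f .$$

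Combining Lemma 5.2 with Proposition 6.1, we find

$$2\pi\beta\,\mathbb E_f\nu(\varphi)=\int\nabla\varphi\cdot\nabla f+\Big(1-\frac\beta4\Big)\int\Delta\varphi\,\log\mu+O\big((1+t)^CR^{-1/12}\big).$$

The second term on the right is exactly the one removed by the recentering in the definition of $\Phi$. Summing over the bumps in $\varphi_t$ gives

$$\frac{d}{d\theta}\log\mathbb Ee^{Y(u_\theta)}=\mathbb E_fY(\varphi_t)=\langle\varphi_t,u_\theta\rangle+O(e^{-t/13}).$$

Since $\langle\varphi_t,u_\theta\rangle=\frac{d}{d\theta}\frac12\|u_\theta\|^2$, integration over $\theta\in[0,1]$ completes the proof. ∎

## Appendix A. The Gaussian barrier estimates

We use two classical bounds for Brownian motion (see [21, 10]), and recall their proofs. First, for $y,T\ge1$,

$$\mathbb P\big(B_r\ge-y-r^{9/20}\ \ \forall r\le T\big)\lesssim y/\sqrt T.\tag{A.1}$$

Call this probability $p(T)$, and let $f(r)=r^{9/20}$. By optional stopping, the expectation of $B_T+y+f(T)$ on the event equals $y+\int_0^Tf'p$. By Harris's inequality for increasing functions of independent increments, this expectation is at least $p(T)\,\mathbb EB_T^+$. Since $\int_1^\infty f'(r)r^{-1/2}dr<\infty$, Gronwall's lemma gives (A.1).

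Second, for every $k>0$ there are $y_1,c>0$ such that for $T\ge1$,

$$\mathbb P\big(B_r\ge k\min(r,T-r)^\alpha-y_1\ \ \forall r\le T,\quad0\le B_T\le1\big)\ge cT^{-3/2}.\tag{A.2}$$

Let $b$ be a Brownian bridge of length $T$, and let $f(r)=2k\big((1+r(T-r)/T)^\alpha-1\big)$. By the Cameron–Martin formula,

$$\mathbb P(b\ge f-1)=\mathbb E\Big[\exp\Big(\int f''b-\tfrac12\int f'^2\Big);\ b\ge-1\Big].$$

Given $b\ge-1$, the process $b+1$ is a three-dimensional Bessel bridge. Its mean at time $r$ is $O((1+\min(r,T-r))^{1/2})$. Since $\alpha<1/2$, Jensen's inequality bounds the right-hand side below by $c\,\mathbb P(b\ge-1)\asymp1/T$. The condition on $B_T$ supplies the remaining factor $T^{-1/2}$.

*Proof of Lemma 3.2.* Put $T=\sigma-\tau$, and use the time variable $s=\sigma-t$. In law, $\Gamma_t=\hat B_s-\hat B_0$, where $\hat B_s$ is a fixed average of a Brownian motion $B$ over $[s,s+1]$.

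For (i), let $m=1+y+\tau+n-\sigma$. We may assume $m\le n^{1/10}$, since otherwise the bound is trivial. Then $T\asymp n$ and $d(t)\le m+\min(s,T-s)$. The event $\Gamma\in\mathfrak B_y$ implies

$$A=\{\hat B_s-\hat B_0\ge-m(m+s)^\alpha\text{ at all grid times }s\le T/3\}.$$

Let $A'$ be the event that $B\ge-1$ on $[0,1]$ and that

$$B_r-\hat B_s\ge-(m+s)^\alpha\qquad\text{for }r\in[s+1,s'+1],$$

for all consecutive grid times $s<s'$, including $s=0$. We have $s'-s\lesssim(m+s)^{3/4}$. Each of these conditions therefore has probability bounded below, and fails with probability at most $Ce^{-c(m+s)^{1/20}}$.

All these events, and $A$, are increasing in the increments of $B$. Harris's inequality gives $\mathbb P(A')\ge c$ and $\mathbb P(A)\lesssim\mathbb P(A\cap A')$. On $A\cap A'$ we have $B_r\ge-Cm^C-r^{9/20}$ for all $r\le T/3$. By (A.1), $\mathbb P(A)\lesssim m^CT^{-1/2}$.

On $\{\Gamma\in\mathfrak B_y\}$ we also have $\Gamma_t-\Gamma_\tau\ge-2m(m+T-s)^\alpha$ for $s\ge2T/3$. This is an event of the same kind for the time-reversed motion, so it obeys the same bound, and it is independent of $A$. Both events are independent of the increment of $B$ over $[2T/5,3T/5]$. Given the other increments, $\Gamma_\tau$ falls in the required interval with probability $O(m^2T^{-1/2})$. Multiplying the three bounds proves (i).

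For (ii), we have $\Xi\le C$ with probability at least $1/2$. Also $d(t)^\alpha\le(1+\tau)^\alpha+\min(s,T-s)^\alpha$. For large $\tau$ it therefore suffices to have

$$\Gamma_t\ge4\min(s,T-s)^\alpha-\tau/2\quad\text{for all }t,\qquad|\Gamma_\tau|\le\tau/2 .$$

Require that $B$ oscillate by at most $1$ on $[0,1]$ and on $[T,T+1]$, and that its increments on $[1,T]$ satisfy the event in (A.2) with $k=4$. These requirements imply the two conditions once $\tau$ is large. Their probability is at least $cn^{-3/2}$, with $c$ independent of $\tau$. ∎
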